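\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\DeclareMathOperator{\Lead}{Lead}
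\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\tr}{tr}

\title[Density of the automorphic spectrum]{A density theorem for the automorphic spectrum of $\SO(n,1)$ and $\SU(n,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected simple Lie group with finite centre which does not have Kazhdan's property (T). We prove that the representations occurring in $L^2(\Gamma\bs G)$, as $\Gamma$ runs over the cocompact lattices, are dense in the unitary dual of $G$. For $\Spin(n,1)$ and $\SU(n,1)$, cyclic covers of congruence quotients suffice.
\end{abstract}

\maketitle

\section{Introduction}

The automorphic dual of a semisimple group $G$ was introduced in \cite{BLS}. It is the closure, in the unitary dual $\widehat G$, of the set of representations which occur in $L^2(\Gamma\bs G)$ for a congruence subgroup $\Gamma$. It is subject to strong restrictions of Ramanujan type; see, for example, \cite{BS}, \cite{Clozel} and \cite{BC}.
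One may ask whether any restriction survives when $\Gamma$ is allowed to be an arbitrary lattice.

The isolation of the trivial representation does not survive, as Randol \cite{Randol} showed using cyclic covers. A complete answer in low dimensions follows from the work of Lubotzky and Shalom \cite{LS}. They proved that surface groups and fibred hyperbolic $3$-manifold groups have property FD, that is, every unitary representation is a limit of representations with finite image. By induction from the lattice, no restriction survives for $\mathrm{PSL}_2(\R)$ and $\mathrm{PSL}_2(\C)$. To our knowledge, the question has been open for $\SO(n,1)$ with $n\ge4$ and for $\SU(n,1)$ with $n\ge2$.

In this paper, we settle the question for every connected simple Lie group with finite centre that does not have property (T), linear or not: \emph{the representations occurring in compact quotients are dense in the whole unitary dual}, see Theorem~\ref{thm:density}. The lattices can be taken in any one commensurability class of cocompact arithmetic lattices of simplest type. For $\Spin(n,1)$ and $\SU(n,1)$, it is enough to use kernels of finite order characters of congruence subgroups. We do not prove property FD for any lattice, and we make no claim about groups with property (T).

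The proof rests on two facts. First, the limits of automorphic representations are closed under tensor products. Second, the leading term of a slowly decaying matrix coefficient determines a Langlands quotient which is weakly contained in the representation, see Theorem~\ref{thm:leading}. Under tensor products the rates of decay add up and the leading terms multiply. Hence it suffices to find a few generators. The rate of decay is moved continuously by the spherical complementary series, and the type of the leading term is supplied by the oscillator representation. For nonlinear groups we also need holomorphic representations of fractional weight. The known classification of the unitary dual shows that these generators reach every non-tempered point.

Several ingredients come from earlier work. The argument for tensor products is that of Burger and Sarnak \cite{BS}, who treated congruence subgroups, and induction from a subgroup is used as in \cite{BLS}. For two spherical complementary series with small parameters, Zhang \cite{Zhang} proved that the tensor product contains the complementary series with the sum of the parameters. We use the theorems of Millson \cite{Millson} and Kazhdan \cite{Kazhdan} on the first Betti number, and the theta series of \cite{BW}. Our construction in fractional weight refines the Heisenberg quotients of Stover and Toledo \cite{ST}, by means of Hecke averages of cohomology classes as in \cite{Venkataramana}.

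The last section contains two applications. The first is the density in $[0,\infty)$ of the Laplace eigenvalues on coclosed forms of compact real and complex hyperbolic manifolds, in each degree below the middle. The second is that every open subset of $\widehat G$ has positive limit multiplicity in some sequence of cyclic covers.

\subsection{Notation and assumptions}

By a theorem of Kostant, a connected simple Lie group fails to have property (T) exactly when it is locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$. If its centre is finite, it is therefore a central quotient of one of the following groups $G=G_q$.
\begin{itemize}
\item \emph{Real case.} Here $\K=\R$, $n\ge3$, $q=1$, $G_1=\Spin(n,1)$ and $\rho=(n-1)/2$.
\item \emph{Complex case.} Here $\K=\C$, $n\ge1$, $q\ge1$, $G_q$ is the connected $q$-fold cover of $G_1=\SU(n,1)$, and $\rho=n$.
\end{itemize}
The group $G$ acts on $\K^{n+1}$ and preserves $[x,y]=\sum_{i\le n}x_i\bar y_i-x_{n+1}\bar y_{n+1}$. We use the following notation.
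\begin{itemize}
\item Let $K$ be the subgroup which preserves the Euclidean norm, and let $\mathfrak g=\mathfrak k\oplus\fp$ be the Cartan decomposition. Compact groups carry their probability measures.
\item Let $e_\pm=(e_n\pm e_{n+1})/\sqrt2$. Let $A=\{a_t\}$, where $a_te_\pm=e^{\pm t}e_\pm$ and $a_t$ fixes $e_1,\dots,e_{n-1}$. We give $G/K$ the invariant metric for which $t\mapsto a_tK$ has unit speed.
\item Let $P=MAN$ be the stabilizer of the line $\K e_+$, with $M\subset K$. Thus $a_{-t}ua_t\to1$ for $u\in N$ as $t\to\infty$. Let $\overline N$ be the opposite group, and fix $w\in K$ with $wa_tw^{-1}=a_{-t}$.
\item Let $\|g\|$ be the operator norm on $\K^{n+1}$. It equals $e^t$ on $Ka_tK$ for $t\ge0$.
\item For unitary representations, $\pi'\prec\pi$ denotes weak containment: $\|\pi'(\phi)\|\le\|\pi(\phi)\|$ for all $\phi\in C_c(G)$. This relation is preserved by tensor products and by induction \cite[Appendix F]{BHV}.
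\end{itemize}

\section{The unitary dual in real rank one}

\begin{definition}
Let $(\sigma,V)$ be a finite dimensional unitary representation of $M$ and let $\nu\in\C$. Let $I(\sigma,\nu)$ be the space of smooth functions $f\colon G\to V$ such that
\[
f(xma_ru)=e^{-(\rho+\nu)r}\sigma(m)^{-1}f(x)\qquad(m\in M,\ u\in N),
\]
on which $G$ acts by left translation. If $\sigma$ is irreducible and $\nu>0$, its $(\mathfrak g,K)$-module has a unique irreducible quotient, which we denote by $J(\sigma,\nu)$.
\end{definition}

By the Langlands classification, an irreducible unitary representation is either tempered or of the form $J(\sigma,\nu)$ with $\nu>0$; see \cite[Chapters VIII and XVI]{Knapp}.

\begin{definition}
In the real case, $M=\Spin(n-1)$, and we describe $\sigma$ by its highest weight $\mu$ in the standard coordinates.

In the complex case, an element of $K$ acts on $e_{n+1}$ by a scalar $e^{i\theta}$. The angle lifts to a homomorphism $\theta\colon K\to\R/2\pi q\Z$. We set $\chi_\kappa=e^{i\kappa\theta}$ for $\kappa\in q^{-1}\Z$. An element of $M$ acts by a matrix $\diag(h,e^{i\theta},e^{i\theta})$ with $h\in\mathrm U(n-1)$. Let $\tau_\mu$ be the representation of $\mathrm U(n-1)$ with highest weight $\mu=(\mu_1\ge\dots\ge\mu_{n-1})$, and set
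\[
\sigma_{\mu,\kappa}=\tau_\mu\otimes\chi_\kappa .
\]
\end{definition}

These are all the irreducible representations of $M$. Since $\det h=e^{-2i\theta}$, we have
\begin{equation}\label{eq:shift}
\sigma_{\mu,\kappa}=\sigma_{\mu-(c,\dots,c),\,\kappa-2c}\qquad(c\in\Z).
\end{equation}
The infinitesimal character of $I(\sigma_{\mu,\kappa},\nu)$ is $(s_1,\dots,s_{n-1},x_+,x_-)$, where
\[
s_i=\mu_i+\frac n2-i,\qquad x_\pm=\frac{\kappa\pm\nu}2 .
\]

The following classification is due to Hirai \cite{Hirai} and Thieleker \cite{Thieleker} in the real case. In the complex case it is due to Ottoson \cite{Ottoson} and Kraljevi\'c \cite{Kraljevic}, and to Puk\'anszky \cite{Pukanszky} for $n=1$. See also \cite{BSB}. It says that $J(\sigma,\nu)$ is unitary exactly up to the first point of reducibility; we write it in our coordinates.

\begin{theorem}\label{thm:classification}
Let $\sigma$ be irreducible and let $\nu>0$.
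\begin{enumerate}
\item In the real case, $J(\sigma,\nu)$ is unitarizable if and only if the entries of $\mu$ are integers and $\nu\le\rho-j$, where $j$ is the number of non-zero entries.
\item In the complex case, $J(\sigma_{\mu,\kappa},\nu)$ is unitarizable if and only if every element of $\frac n2+\Z$ in the open interval $(x_-,x_+)$ is one of $s_1,\dots,s_{n-1}$.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex:forms}
For $\mu=0$ and $|\kappa|<n$, condition (2) reads $\nu\le n-|\kappa|$. Suppose that $\mu$ has $p$ entries $1$, has $p'$ entries $-1$, and is zero otherwise, and let $\kappa=p'-p$. Then (2) reads $\nu\le n-p-p'$, and at the end point the infinitesimal character is that of the trivial representation.
\end{example}

\section{Approximable representations}

We fix a totally real number field $F\ne\Q$. We also fix a quadratic form over $F$ (real case), or a hermitian form over a CM quadratic extension of $F$ (complex case), in $n+1$ variables. We assume that it has signature $(n,1)$ at one real place and is definite at the others. The $F$-points of its spin group or special unitary group form a countable dense subgroup of $G_1$. Let $G_F$ be the preimage of this subgroup in $G$, which is dense as well. The congruence subgroups are cocompact lattices in $G_1$.

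\begin{definition}
If $q=1$, let $\cL$ be the family of finite index subgroups of congruence subgroups $\Gamma_0$ which contain $[\Gamma_0,\Gamma_0]$. If $q>1$, let $\cL$ be the family of all finite index subgroups of preimages of congruence subgroups. We call a unitary representation $\pi$ of $G$ \emph{approximable} if
\[
\pi\prec\bigoplus_{\Gamma\in\cL}L^2(\Gamma\bs G).
\]
\end{definition}

The family $\cL$ is stable under finite intersections and under conjugation by $G_F$. Approximability passes to direct sums, complex conjugates and weakly contained representations, and to pullbacks from $G_1$ to $G_q$. We write $R_\Gamma$ for the representation on $L^2(\Gamma\bs G)$.

\begin{lemma}\label{lem:descent}
Let $Z$ be a central subgroup of $G$, and let $\pi$ be an approximable representation which is trivial on $Z$. Then $\pi\prec\bigoplus_{\Gamma\in\cL}L^2(\Gamma Z\bs G)$.
\end{lemma}

\begin{proof}
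Apply the inequality $\|\pi(\phi)\|\le\sup_\Gamma\|R_\Gamma(\phi)\|$ to $Z$-invariant functions $\phi$.
\end{proof}

\begin{lemma}[cf. \cite{BLS}]\label{lem:limit}
Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be members of $\cL$ with intersection $\Lambda$. Then $L^2(\Lambda\bs G)$ is approximable. In particular, $L^2(G_1)$ is approximable.
\end{lemma}

\begin{proof}
Let $f\in C_c(\Lambda\bs G)$ and $\phi\in C_c(G)$. Since $\Gamma_1$ is discrete, a given compact subset of $\Lambda\bs G$ maps injectively to $\Gamma_j\bs G$ for large $j$. Thus summation over the fibres preserves the norms of $f$ and $R_\Lambda(\phi)f$ for large $j$. It also commutes with $G$. Hence $\|R_\Lambda(\phi)\|\le\sup_j\|R_{\Gamma_j}(\phi)\|$. For the last assertion, take principal congruence subgroups.
\end{proof}

\begin{definition}
Let $\Gamma\in\cL$ and $\gamma\in G_F$, and set $\Gamma_\gamma=\Gamma\cap\gamma^{-1}\Gamma\gamma$. For $f\in L^2(\Gamma\bs G)$, let $T_\gamma f(g)$ be the average of $f(\gamma\gamma'g)$ over $\gamma'\in\Gamma_\gamma\bs\Gamma$.
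\end{definition}

The Hecke operator $T_\gamma$ is a contraction with adjoint $T_{\gamma^{-1}}$. A product of two Hecke operators is a convex combination of Hecke operators. With probability measures on the quotients, we have
\begin{equation}\label{eq:hecke}
\int_{\Gamma_\gamma\bs G}|f(\gamma g)-f(g)|^2\rd g=2\|f\|^2-2\operatorname{Re}\langle T_\gamma f,f\rangle .
\end{equation}
Hence a function fixed by a convex combination of the $T_\gamma$ is left invariant under each $\gamma$ that occurs with positive weight. The same statements hold for differential forms on $\Gamma\bs G/K$.

\begin{lemma}[cf. \cite{BS}]\label{lem:tensor}
The tensor product of two approximable representations is approximable.
\end{lemma}

\begin{proof}
Since $\cL$ is stable under intersections, it suffices to treat $R_\Gamma\otimes R_\Gamma=L^2(X\times X)$, where $X=\Gamma\bs G$ and $\Gamma\in\cL$. Let $m_\gamma$ be the image of the probability measure on $\Gamma_\gamma\bs G$ under $g\mapsto(\Gamma g,\Gamma\gamma g)$. The integral of $f\otimes f'$ against $m_\gamma$ is $\int_Xf\cdot T_\gamma f'$.

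We choose a self-adjoint convex combination $T$ of all the $T_\gamma$ in which every weight is positive. A function fixed by $T$ is invariant under the dense subgroup $G_F$, so it is constant. By the mean ergodic theorem, the Ces\`aro means of the powers of $T$ converge to the projection onto the constants. Therefore a sequence of convex combinations of the $m_\gamma$ converges weakly to the product measure on $X\times X$.

Let $\phi\in C_c(G)$ and $C=\sup_{\Gamma'\in\cL}\|R_{\Gamma'}(\phi)\|$. As $\Gamma_\gamma\in\cL$, every $f\in C(X\times X)$ satisfies
\[
\int|(R_\Gamma\otimes R_\Gamma)(\phi)f|^2\rd m_\gamma\le C^2\int|f|^2\rd m_\gamma .
\]
Both integrands are continuous, so the inequality passes to the product measure.
\end{proof}

\section{On the leading term of a matrix coefficient}

In this section, we prove Theorem~\ref{thm:leading}, which is how we will recognize Langlands quotients inside tensor products. No lattice is involved.

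\begin{definition}
Let $\pi$ be a unitary representation of $G$. Let $E$ be a finite dimensional $K$-stable subspace with orthogonal projection $p_E$, and set $\Phi(g)=p_E\pi(g)|_E$. Suppose that, for some $\eps\ge0$, the limit
\[
B=\lim_{t\to\infty}e^{\eps t}\Phi(a_t)\in\End(E)
\]
exists. It commutes with $M$. We write $(W,\eps)\in\Lead(\pi)$ if the representation $W$ of $M$ embeds in $B(E)$ for some such $E$.
\end{definition}

The next lemma is immediate from the definition.

\begin{lemma}\label{lem:product}
If $(W,\eps)\in\Lead(\pi)$ and $(W',\eps')\in\Lead(\pi')$, then
\[
(W\otimes W',\eps+\eps')\in\Lead(\pi\otimes\pi'),\qquad(\overline W,\eps)\in\Lead(\overline\pi).
\]
\end{lemma}

\begin{lemma}\label{lem:cartan}
Let $\Phi$ and $B$ be as above. If $g_j,g_j'\to1$ in $G$ and $r_j\to\infty$, then $e^{\eps r_j}\Phi(g_ja_{r_j}g_j')\to B$.
\end{lemma}

\begin{proof}
We write $g_ja_{r_j}g_j'=k_ja_{t_j}k_j'$ with $t_j\ge0$. It suffices to prove the claim along a subsequence of any given subsequence, so we assume that $k_j\to k$ and $k_j'\to k'$. As matrices, $e^{-r_j}g_ja_{r_j}g_j'$ converges to the orthogonal projection $p$ onto $\K e_+$. Hence $t_j-r_j\to0$ and $kpk'=p$. The last equation gives $k'\in M$. Since $M$ commutes with $A$, we may change the decompositions so that $k'=1$.

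We now write $g_j'k_j'^{-1}=\bar u_jb_ju_j\in\overline N\cdot MA\cdot N$, with all three factors tending to $1$. Then
\[
g_j^{-1}k_ja_{t_j-r_j}=(a_{r_j}\bar u_ja_{-r_j})\,b_j\,(a_{r_j}u_ja_{-r_j}).
\]
The left hand side tends to $k$, and the first two factors on the right tend to $1$. Since $N$ is closed, we obtain $k\in K\cap N=\{1\}$. The claim follows from $\Phi(k_ja_{t_j}k_j')=\pi(k_j)\Phi(a_{t_j})\pi(k_j')$.
\end{proof}

\begin{theorem}\label{thm:leading}
Let $\sigma$ be irreducible and let $0<\eps<\rho$. If $(\sigma,\eps)\in\Lead(\pi)$, then $J(\sigma,\rho-\eps)$ is unitarizable and weakly contained in $\pi$.
\end{theorem}

\begin{proof}
We set $\nu=\rho-\eps$. We fix $E$ and an $M$-submodule $V\subset E$ isomorphic to $\sigma$ such that $B|_V\ne0$. The existence of $B$ gives $\|\Phi(g)\|\le C\|g\|^{-\eps}$ for all $g$.

\emph{Step 1: a kernel.} An element $x\notin P$ has a Bruhat decomposition $x=u_1wma_ru_2$. We have $a_{-t}xa_t=w\,g_ta_{2t+r}g_t'\,m$, where
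\[
g_t=w^{-1}a_{-t}u_1a_tw\to1,\qquad g_t'=ma_{-t}u_2a_tm^{-1}\to1 .
\]
By Lemma~\ref{lem:cartan},
\[
\Psi(x):=\lim_{t\to\infty}e^{2\eps t}\Phi(a_{-t}xa_t)=e^{-\eps r}\pi(w)B\pi(m).
\]
Thus $\Psi$ is continuous on $G\setminus P$, and
\begin{equation}\label{eq:equiv}
\Psi(m'xma_ru)=e^{-\eps r}\pi(m')\Psi(x)\pi(m)\qquad(m,m'\in M,\ u\in N).
\end{equation}
We set $\ell(x)=|[xe_+,e_+]|$. Since $\|a_{-t}xa_t\|\ge|[xa_te_+,a_te_+]|=e^{2t}\ell(x)$, we have
\begin{equation}\label{eq:dom}
e^{2\eps t}\|\Phi(a_{-t}xa_t)\|\le C\ell(x)^{-\eps}\qquad\text{for all }t .
\end{equation}
The integral of $\ell^{-\eps}$ over $K$ is a multiple of the integral of $|1-z_n|^{-\eps}$ over the unit sphere of $\K^n$. It is finite because $\eps<\rho$. By the Iwasawa decomposition of $gk$, the function $\ell(k'^{-1}gk)^{-\eps}$ is then integrable on $K\times K$ for every $g\in G$.

\emph{Step 2: an invariant form.} We regard $E$ as a representation of $M$. For $f,f'\in I(E,\nu)$, we set
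\begin{align*}
v_t(f)&=e^{\eps t}\int_K\pi(ka_t)f(k)\rd k,\\
Q(f,f')&=\iint_{K\times K}\langle\Psi(k'^{-1}k)f(k),f'(k')\rangle\rd k\rd k' .
\end{align*}
By \eqref{eq:dom} and dominated convergence,
\[
\lim_{t\to\infty}\langle\pi(g)v_t(f),v_t(f')\rangle=\iint_{K\times K}\langle\Psi(k'^{-1}gk)f(k),f'(k')\rangle\rd k\rd k' .
\]
By \eqref{eq:equiv} and $\eps+\nu=\rho$, the function $x\mapsto\Psi(k'^{-1}gx)f(x)$ is multiplied by $e^{-2\rho r}$ under right translation by $ma_ru$. The integral over $K$ of such a function is invariant under left translation by $G$. Therefore
\begin{equation}\label{eq:limit}
\lim_{t\to\infty}\langle\pi(g)v_t(f),v_t(f')\rangle=Q(gf,f').
\end{equation}
It follows that $Q$ is hermitian and positive semidefinite. It is $G$-invariant because $\pi$ is unitary, and it is continuous for the supremum norm on $K$. For $\phi\in C_c(G)$, we integrate \eqref{eq:limit} against $\phi^**\phi$ and obtain
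\begin{equation}\label{eq:weak}
Q(\phi f,\phi f)=\lim_{t\to\infty}\|\pi(\phi)v_t(f)\|^2\le\|\pi(\phi)\|^2Q(f,f).
\end{equation}

\emph{Step 3: non-vanishing.} We take $v\in V$ with $Bv\ne0$ and set $v'=\pi(w)Bv$. Let $\phi_j$ be a smooth approximate identity on $K$. We define $f_j\in I(V,\nu)$ and $f_j'\in I(E,\nu)$ by
\[
f_j(k)=\int_M\phi_j(km)\pi(m)v\rd m,\qquad f_j'(k)=\int_M\phi_j(wkm)\pi(m)v'\rd m .
\]
By \eqref{eq:equiv}, $Q(f_j,f_j')\to\langle\Psi(w)v,v'\rangle=\|Bv\|^2>0$. The Cauchy--Schwarz inequality shows that $Q$ is non-zero on $I(V,\nu)\cong I(\sigma,\nu)$, hence on its $K$-finite vectors.

The quotient of this $(\mathfrak g,K)$-module by the radical of $Q$ is non-zero, unitary and of finite length. It is therefore semisimple, so it equals the unique irreducible quotient $J(\sigma,\nu)$. By \eqref{eq:weak}, its completion is weakly contained in $\pi$.
\end{proof}

\section{The density theorem}

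The generators we need are given by the following theorem. We write $\Sym^{\le l}$ for the sum of the symmetric powers of degree at most $l$.

\begin{theorem}\label{thm:generators}
There exist approximable representations with the following properties.
\begin{enumerate}
\item For $0<\delta<\rho$, a representation $\pi_\delta$ of $G_1$ with $(\mathbf 1,\delta)\in\Lead(\pi_\delta)$.
\item For $n\ge2$, a representation $\Omega$ of $G_1$ such that, for all $l$,
\[
(\Sym^{\le l}(\C^{n-1})\otimes\chi,\,1)\in\Lead(\Omega).
\]
Here $\chi$ is trivial in the real case, and $\chi=\chi_{-1}$ in the complex case.
\item For $q>1$ and non-zero $\kappa\in q^{-1}\Z$, a representation $\cD_\kappa$ of $G_q$ on which the centre acts by $\chi_\kappa$, with $(\chi_\kappa,|\kappa|)\in\Lead(\cD_\kappa)$.
\end{enumerate}
\end{theorem}

We postpone the proof and first deduce our main result.

\begin{theorem}\label{thm:density}
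Every unitary representation of $G_q$ is approximable. In particular, the following hold.
\begin{enumerate}
\item Let $H$ be a connected simple Lie group with finite centre and without property \textup{(T)}. The irreducible representations which occur in $L^2(\Gamma\bs H)$ for some cocompact lattice $\Gamma$ are dense in $\widehat H$.
\item For $H=\Spin(n,1)$ with $n\ge3$ and for $H=\SU(n,1)$, this remains true if $\Gamma$ only runs over the kernels of finite order characters of congruence subgroups of the fixed $F$-form.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof that Theorem~\ref{thm:generators} implies Theorem~\ref{thm:density}]
Assertion (1) follows from the first sentence and Lemma~\ref{lem:descent}. For (2), note that if $\Gamma_0/\Gamma$ is finite abelian, then $L^2(\Gamma\bs G)$ is a sum of representations induced from characters of $\Gamma_0$. It remains to show that every irreducible unitary representation $\pi$ of $G=G_q$ is approximable. We let $\pi_0$ and $\cD_0$ denote the trivial representation.

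Suppose first that $\pi$ is tempered. If $q=1$, we apply Lemma~\ref{lem:limit}. If $q>1$, let $Z$ be the kernel of $G_q\to G_1$. The representation $\cD_\kappa\otimes L^2(G_1)$ is a multiple of $\Ind_Z^G\chi_\kappa$, and it is approximable by Lemma~\ref{lem:tensor}. The $\chi_\kappa$ restrict to all the characters of $Z$. Hence $L^2(G)$ is approximable, and so is $\pi$.

Suppose next that $\pi=J(\sigma,\nu)$ with $\nu>0$, and set $\eps=\rho-\nu$. We will show that $\eps\ge0$, and that $(\sigma,\eps)\in\Lead(\Pi)$ for a tensor product $\Pi$ of the representations in Theorem~\ref{thm:generators} and their conjugates. If $\eps>0$, Lemma~\ref{lem:tensor} and Theorem~\ref{thm:leading} then finish the proof. If $\eps=0$, all the factors below are trivial, so $\sigma$ and $\pi=J(\mathbf 1,\rho)$ are trivial.

\emph{Real case.} By Theorem~\ref{thm:classification}, $\mu$ is integral with $j\le\eps$ non-zero entries, and $j<\rho$. The algebra $\Sym(\C^{n-1})^{\otimes j}$ is an integral domain and contains $\bigwedge^i\C^{n-1}$ for $i\le j$. Taking products of highest weight vectors, we see that it contains $\sigma$. By Lemma~\ref{lem:product}, we can take $\Pi=\Omega^{\otimes j}\otimes\pi_{\eps-j}$.

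\emph{Complex case.} Let $\sigma=\sigma_{\mu,\kappa}$. Let $y_+$ be the least element of $\frac n2+\Z$ with $y_+\ge x_+$, and let $y_-$ be the greatest one with $y_-\le x_-$. We set
\[
l=y_+-y_-,\qquad a=\#\{i: s_i\ge y_+\},\qquad b=\#\{i:s_i\le y_-\}.
\]
By Theorem~\ref{thm:classification}, the $l-1$ numbers $y_+-1,\dots,y_-+1$ are $s_{a+1},\dots,s_{a+l-1}$. Hence $a+b=n-l$. For the integer $c=y_+-\frac n2+a$, we obtain
\[
\mu_i\ge c\ \ (i\le a),\qquad\mu_i=c\ \ (a<i\le n-1-b),\qquad\mu_i\le c\ \ (i>n-1-b),
\]
and $y_++y_-=2c+b-a$. Thus $\mu'=\mu-(c,\dots,c)$ has at most $a$ positive and at most $b$ negative entries. As in the real case, $\tau_{\mu'}$ occurs in
\[
\Sym(\C^{n-1})^{\otimes a}\otimes\Sym(\overline{\C^{n-1}})^{\otimes b}.
\]
Therefore $(\sigma_{\mu',b-a},\,a+b)\in\Lead(\Omega^{\otimes a}\otimes\overline\Omega{}^{\otimes b})$. For $n=1$ we have $a=b=0$, and $\Omega$ is not needed.

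We set $\alpha_+=y_+-x_+\ge0$, $\alpha_-=x_--y_-\ge0$ and $\kappa'=\alpha_--\alpha_+$. From $\kappa=x_++x_-$ and $\nu=x_+-x_-$, we get
\[
\kappa-2c=b-a+\kappa',\qquad\eps=a+b+\alpha_++\alpha_- .
\]
In particular, $\kappa'\in q^{-1}\Z$ and $\delta:=\eps-a-b-|\kappa'|\ge0$. If $q=1$, the reflection $y\mapsto\kappa-y$ preserves $\frac n2+\Z$ and exchanges $x_+$ and $x_-$, so $\kappa'=0$. By \eqref{eq:shift}, $\sigma=\sigma_{\mu',b-a}\otimes\chi_{\kappa'}$. Hence we can take
\[
\Pi=\Omega^{\otimes a}\otimes\overline\Omega{}^{\otimes b}\otimes\cD_{\kappa'}\otimes\pi_\delta. \qedhere
\]
\end{proof}

\subsection{The spherical complementary series}

We recall the following result. For $\SU(1,1)$ it is clear, since the quotients are closed surfaces of genus at least two.

\begin{theorem}[\cite{Millson}, \cite{MR}, \cite{Kazhdan}]\label{thm:betti}
There exists a torsion-free congruence subgroup $\Gamma_0\subset G_1$ with a surjective homomorphism $\xi\colon\Gamma_0\to\Z$.
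\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:generators} \textup{(1)}]
Let $\pi_\delta=J(\mathbf 1,\rho-\delta)$. This is the spherical representation with Laplace eigenvalue $\delta(2\rho-\delta)$. By Harish-Chandra's asymptotic formula, its spherical function at $a_t$ is asymptotic to a positive multiple of $e^{-\delta t}$. Thus $(\mathbf 1,\delta)\in\Lead(\pi_\delta)$.

We choose a smooth function $\tilde\xi$ on $G_1/K$ with $\tilde\xi(\gamma x)=\tilde\xi(x)+\xi(\gamma)$ for $\gamma\in\Gamma_0$. The group $\Gamma_l=\xi^{-1}(l\Z)$ belongs to $\cL$. For $l\ge2$, the function $e^{2\pi i\tilde\xi/l}$ on $\Gamma_l\bs G_1/K$ is orthogonal to the constants and has Rayleigh quotient $O(l^{-2})$. Hence $\pi_{\delta_l}$ occurs in $L^2(\Gamma_l\bs G_1)$ for large $l$, with $\delta_l>0$ and $\delta_l\to0$.

By Lemmas~\ref{lem:tensor} and~\ref{lem:product} and Theorem~\ref{thm:leading}, $\pi_{r\delta_l}$ is approximable for every positive integer $r$ with $r\delta_l<\rho$. These parameters are dense in $(0,\rho)$. The spherical function depends continuously on $\delta$, uniformly on compact sets. Hence every $\pi_\delta$ is approximable.
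\end{proof}

\subsection{The oscillator representation}

In the complex case, we use the following facts from \cite[Chapter VIII, \S\S2 and 5]{BW}; see also \cite{Kazhdan}.

\begin{theorem}\label{thm:theta}
Let $n\ge2$. One of the two oscillator representations restricts to a unitary representation of $\SU(n,1)$ on the Fock space, with orthogonal basis the monomials $z^\alpha$ in $z_1,\dots,z_{n+1}$, which has the following properties.
\begin{enumerate}
\item For $j\ge0$, the monomials with $\alpha_1+\dots+\alpha_n-\alpha_{n+1}=j$ span an irreducible subrepresentation $V_j$. The homogeneous polynomials of degree $j$ in $z_1,\dots,z_n$ form the $K$-type $\Sym^j(\C^n)\otimes\chi_{-1}$.
\item The subgroup $\SU(1,1)\supset A$ acts only on the variables $z_n,z_{n+1}$. The vector $z_n^r$ generates a lowest weight representation of weight $r+1$.
\item Each $V_j$ occurs in $L^2(\Gamma\bs G_1)$ for some congruence subgroup $\Gamma$.
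\end{enumerate}
\end{theorem}

The embedding in (3) is given by a theta series. One uses the Gaussian at the definite places, and at the finite places a coset so sparse that a single term of the series dominates.

\begin{proof}[Proof of Theorem~\ref{thm:generators} \textup{(2)}]
In the complex case, we take $\Omega=\bigoplus_{j\ge0}V_j$. Let $E$ be the space of polynomials of degree at most $l$ in $z_1,\dots,z_n$. By Theorem~\ref{thm:theta} (2), we have $\Phi(a_t)z^\alpha=(\cosh t)^{-1-\alpha_n}z^\alpha$ on $E$. Hence $e^t\Phi(a_t)$ converges to twice the projection onto the polynomials in $z_1,\dots,z_{n-1}$, as required.

In the real case, we take $\Omega=L^2(\R^{n+1})$ with the linear action. Let $x_0$ be an $F$-rational vector with $[x_0,x_0]>0$, and let $H_0$ be its stabilizer. Decomposing $\R^{n+1}$ into hyperboloids, we see that $\Omega$ is a sum of multiples of $L^2(H_0\bs G)$ and $L^2(K\bs G)$. The second is contained in $L^2(G)$, so it is approximable. For the first, we fix a congruence subgroup $\Gamma$ and a $\Gamma$-stable lattice $L\subset F^{n+1}$ containing $x_0$. The congruence subgroups
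\[
\{\gamma\in\Gamma:\gamma x_0-x_0\in j!\,L\}\qquad(j\ge1)
\]
decrease to $\Lambda=\Gamma\cap H_0$, which is a cocompact lattice in $H_0$. Thus $L^2(H_0\bs G)\subset L^2(\Lambda\bs G)$ is approximable by Lemma~\ref{lem:limit}.

Let $E$ be the space of polynomials of degree at most $l$ multiplied by $e^{-|x|^2/2}$. We write $x=y+ue_++ve_-$ with $y\in\R^{n-1}$. For $f,f'\in E$, a change of variable and dominated convergence give
\begin{align*}
e^t\langle\Omega(a_t)f,f'\rangle&=\int f(y,e^{-t}u,v)\overline{f'(y,u,e^{-t}v)}\rd y\rd u\rd v\\
&\longrightarrow\int f(y,0,v)\overline{f'(y,u,0)}\rd y\rd u\rd v .
\end{align*}
The limit form is positive definite on the subspace where the polynomial depends only on $y$. Hence $B$ is injective on this subspace, which is isomorphic to $\Sym^{\le l}(\C^{n-1})$.
\end{proof}

\subsection{Fractional weights}

We are now in the complex case. Let $\widetilde G$ be the universal cover of $G_1$. We extend the differential of $\theta$ by zero on $\fp$, and we also write $\theta$ for the resulting left invariant $1$-form on $\widetilde G$. Its exterior derivative is the pullback of an invariant $2$-form $\eta$ on $G/K$. For one of the two invariant complex structures, there is an orthonormal basis $X_1,Y_1,\dots,X_n,Y_n$ of $\fp$ such that $Y_i$ is the image of $X_i$ under the complex structure and
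\[
\eta(X_i,Y_i)=-\theta([X_i,Y_i])=2 .
\]
Thus $\eta$ is twice the K\"ahler form. We write $\av$ for the average over a compact quotient; it does not change on passing to a finite cover.

The next lemma says that $\eta$ is an almost positive combination of cup products. Without the positivity, it is the main point of \cite{ST}.

\begin{lemma}\label{lem:cup}
Let $\eps'>0$. There exist a torsion-free congruence subgroup $\Gamma$, finitely many real functions $x_j,y_j$ on $G/K$ with $\Gamma$-invariant differentials, and a $\Gamma$-invariant real $1$-form $\beta$, such that
\[
\eta=\sum_jdx_j\wedge dy_j+d\beta,\qquad\frac12\sum_j\av\bigl(|dx_j|^2+|dy_j|^2\bigr)\le2n+\eps' .
\]
\end{lemma}

\begin{proof}
For a closed $2$-form $\omega$ on a compact quotient, we set $\tr\omega=\av\sum_i\omega(X_i,Y_i)$. This depends only on the cohomology class, it is preserved by Hecke operators, and $\tr\eta=2n$.

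Let $\Gamma_0$ be as in Theorem~\ref{thm:betti}. By Hodge theory, there is a non-constant holomorphic function $x+iy$ on $G/K$ with $\Gamma_0$-invariant differential. The Cauchy--Riemann equations give $\tr(dx\wedge dy)=\av|dx|^2=\av|dy|^2$, and we normalize this number to be $2n$. Let $c$ be the class of $dx\wedge dy$ in $H^2(\Gamma_0\bs G/K,\R)$.

We identify this finite dimensional space with the harmonic forms. By \eqref{eq:hecke}, a form fixed by all the $T_\gamma$ is $G$-invariant, so it is a multiple of $\eta$. The same is then true for the $T_\gamma$ with $\gamma$ in a suitable finite symmetric set containing $1$. Let $T$ be their average. It is self-adjoint with spectrum in $(-1,1]$. Hence $T^l$ converges to the projection $T^\infty$ onto $\R\eta$, and comparing traces gives $T^\infty c=[\eta]$.

The limit lies in the finite dimensional algebra $\R[T]$. If $1,T,\dots,T^d$ is a basis of this algebra, we can therefore write
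\[
[\eta]=T^lc-\sum_{i=0}^db_{l,i}T^ic,\qquad b_{l,i}\to0\quad(l\to\infty).
\]
We fix $l$ with $2n\sum_i|b_{l,i}|\le\eps'$. Each $T^ic$ is represented by a convex combination of translates of $dx\wedge dy$ by elements of $G_F$. The finitely many translates of $dx$ and $dy$ that occur are invariant under a congruence subgroup $\Gamma\subset\Gamma_0$. A translate with coefficient $b$ can be written as $dx_j\wedge dy_j$, where $x_j$ and $\pm y_j$ are $|b|^{1/2}$ times the translates of $x$ and $y$. It contributes $2n|b|$ to the sum in the statement, and the coefficients have absolute sum at most $1+\sum_i|b_{l,i}|$.
\end{proof}

\begin{definition}
For a smooth unit vector $v$ in a unitary representation, we call $e(v)=\sum_i(\|X_iv\|^2+\|Y_iv\|^2)$ the \emph{energy} of $v$.
\end{definition}

If $K$ acts on $v$ by $\chi_\kappa$, then expanding $\|(X_i\pm iY_i)v\|^2\ge0$ gives
\begin{equation}\label{eq:lower}
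e(v)\ge2n|\kappa| .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $q>1$ and let $\kappa\in q^{-1}\Z$ be non-zero. There are smooth unit vectors in approximable representations of $G_q$, on which $K$ acts by $\chi_\kappa$, whose energies tend to $2n|\kappa|$.
\end{lemma}

\begin{proof}
We fix $\eps'>0$ and the data of Lemma~\ref{lem:cup}. Let $\widetilde\Gamma\subset\widetilde G$ be the preimage of $\Gamma$. Let $\mathcal H$ be the Heisenberg group with coordinates $(x_j,y_j,z)$ and left invariant forms
\[
dx_j,\qquad dy_j,\qquad\zeta=dz+\tfrac12\sum_j(x_jdy_j-y_jdx_j).
\]
The $1$-form $\theta-\beta-\frac12\sum_j(x_jdy_j-y_jdx_j)$ on $\widetilde G$ is closed, hence equal to $dz$ for some function $z$. We obtain a map $\Theta=(x_j,y_j,z)\colon\widetilde G\to\mathcal H$ with $\Theta^*\zeta=\theta-\beta$. The pullbacks of all left invariant forms are $\widetilde\Gamma$-invariant. Hence there is a homomorphism $\iota\colon\widetilde\Gamma\to\mathcal H$ with $\Theta(\gamma g)=\iota(\gamma)\Theta(g)$. For $k$ in the preimage of $K$, we have $\Theta(gk)=\Theta(g)\cdot(0,0,\theta(k))$.

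Let $m$ be a positive integer and set $\lambda=\kappa/m$. Let $U$ be the Schr\"odinger representation of $\mathcal H$ with central character $e^{i\lambda z}$. Its Gaussian unit vector $v_0$ satisfies
\[
\|U(W)v_0\|^2=\frac{|\lambda|}2\sum_j\bigl(dx_j(W)^2+dy_j(W)^2\bigr)+\lambda^2\zeta(W)^2\qquad(W\in\operatorname{Lie}\mathcal H).
\]
We set $s(g)=U(\Theta(g))v_0$. Then $s(gk)=e^{i\lambda\theta(k)}s(g)$, so $s$ descends to $G_{qm}$. Likewise $U\circ\iota$ descends to the preimage $\Gamma'$ of $\Gamma$ in $G_{qm}$. Thus $s$ is a smooth unit vector in $\Ind_{\Gamma'}^{G_{qm}}(U\circ\iota)$, and
\[
e(s)\le|\lambda|(2n+\eps')+\lambda^2\av|\beta|^2 .
\]

The image of $U\circ\iota$ is a finitely generated nilpotent group, hence amenable and residually finite. So $U\circ\iota$ is weakly contained in the sum of the regular representations of the finite quotients of $\Gamma'$. Therefore the induced representation is approximable.

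By Lemma~\ref{lem:tensor}, $v=s^{\otimes m}$ lies in an approximable representation of $G_{qm}$, and $K$ acts on it by $\chi_\kappa$. The subrepresentation generated by $v$ factors through $G_q$, and it is approximable on $G_q$ by Lemma~\ref{lem:descent}. The linear form $X\mapsto\langle Xs,s\rangle$ on $\fp$ is $K$-invariant, hence zero. Thus
\[
e(v)=m\,e(s)\le|\kappa|(2n+\eps')+\frac{\kappa^2}m\av|\beta|^2 .
\]
We let $m\to\infty$ and then $\eps'\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generators} \textup{(3)}]
We decompose the representations in Lemma~\ref{lem:energy} into direct integrals. Almost all components are approximable, and the energy of a vector is an average of the energies of its components. In view of \eqref{eq:lower}, we may therefore assume that the representations in the lemma are irreducible.

Let $v$ be a unit vector of type $\chi_\kappa$ and energy $e$ in an irreducible unitary representation $\pi$. Its matrix coefficient is a spherical function of type $\chi_\kappa$. By \cite{FJ}, we have
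\[
\langle\pi(a_t)v,v\rangle=(\cosh t)^{-|\kappa|}\,{}_2F_1\Bigl(\frac{n-|\kappa|+\nu}2,\frac{n-|\kappa|-\nu}2;n;-\sinh^2t\Bigr),
\]
where $\nu^2=n^2+\kappa^2-e$. As $e\to2n|\kappa|$, we have $\nu^2\to(n-|\kappa|)^2$. So the hypergeometric factor tends to $1$, uniformly on compact sets. Hence the function
\[
k_1a_tk_2\longmapsto\chi_\kappa(k_1k_2)(\cosh t)^{-|\kappa|}
\]
is positive definite, and the cyclic representation $\cD_\kappa$ that it defines is approximable. Taking for $E$ the line spanned by the cyclic vector, we obtain $(\chi_\kappa,|\kappa|)\in\Lead(\cD_\kappa)$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:generators} and~\ref{thm:density}.

\section{Applications}

In this section, we assume that $G=G_1$.

\subsection{Eigenvalues on differential forms}

We consider the closed manifolds $\Gamma\bs G/K$, where $\Gamma$ runs over the kernels of finite order characters of torsion-free congruence subgroups.

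\begin{corollary}
In the real case, let $0\le p<(n-1)/2$. The eigenvalues of the Hodge Laplacian on coclosed $p$-forms of these manifolds are dense in $[0,\infty)$. In the complex case, the same holds for coclosed forms of type $(p,p')$ whenever $p+p'\le n-1$.
\end{corollary}

\begin{proof}
In the real case, let $\sigma=\bigwedge^p\C^{n-1}$ and $r=\rho-p$. In the complex case, let $\sigma$ be as in Example~\ref{ex:forms} and let $r=n-p-p'$. Let $\nu$ be purely imaginary, or let $0<\nu<r$ with $2\nu\notin\Z$. In the second case $I(\sigma,\nu)$ is irreducible, so in both cases it defines a unitary representation $\pi$.

The $M$-type $\sigma$ occurs in the forms of the given type (up to complex conjugation, which does not affect the spectrum). It does not occur in the forms of total degree one less. By Frobenius reciprocity, $\pi$ carries a non-zero form $\alpha$ of the given type, and $\alpha$ is coclosed. By Kuga's lemma, $\Delta\alpha=\lambda\alpha$ with $\lambda=r^2-\nu^2$. These values of $\lambda$ are dense in $[0,\infty)$.

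Let $L=d^*d$ in the real case and $L=(\bar\partial\partial)^*\bar\partial\partial$ in the complex case. The operator $L$ commutes with $\Delta$, and its image consists of coclosed forms. We have $L\alpha\ne0$, because $\alpha$ is coclosed and $\lambda>0$.

Let $\varphi$ be a continuous function supported in a small neighbourhood of $\lambda$, with $\varphi(\lambda)\ne0$. The heat kernel of $\Delta$ and its derivatives are integrable on $G$ \cite{BM}. Hence $\varphi(\Delta)L$ is given, in all unitary representations, by one matrix over $C^*(G)$. It is non-zero in $\pi$. By Theorem~\ref{thm:density}, it is non-zero on one of our manifolds; we can arrange torsion-freeness by raising the level. This manifold has a coclosed eigenform of the given type with eigenvalue in the support of $\varphi$.
\end{proof}

\subsection{Limit multiplicities in cyclic covers}

For a subset $\mathcal U\subset\widehat G$, let $m(\mathcal U,\Gamma)$ be the number of irreducible summands of $L^2(\Gamma\bs G)$ which lie in $\mathcal U$. Along a normal tower with trivial intersection, a bounded non-tempered set has limit multiplicity zero by a theorem of Delorme \cite{Delorme}. On the other hand, Phillips and Sarnak \cite{PS} found that the Fermat curves give positive density to the complementary series of $\mathrm{PSL}_2(\R)$. The second behaviour occurs near every point of $\widehat G$.

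\begin{corollary}
Let $\mathcal U\subset\widehat G$ be a non-empty open set. There exist $\Gamma\in\cL$ and a surjection $\xi\colon\Gamma\to\Z$ such that
\[
\liminf_{l\to\infty}\frac{m(\mathcal U,\xi^{-1}(l\Z))}{l}>0 .
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:density}, we have $m(\mathcal U,\Gamma)>0$ for some $\Gamma\in\cL$. After intersecting $\Gamma$ with the group of Theorem~\ref{thm:betti}, we have a surjection $\xi\colon\Gamma\to\Z$. We set $R_t=\Ind_\Gamma^Ge^{it\xi}$.

If $t_j\to0$, then $R_0\prec\bigoplus_jR_{t_j}$ by the continuity of induction. The complement of $\mathcal U$ is closed. Hence there is $t_0\in(0,\pi)$ such that $R_t$ has a summand in $\mathcal U$ whenever $|t|<t_0$. The space $L^2(\xi^{-1}(l\Z)\bs G)$ is the sum of the $R_{2\pi j/l}$ over $j\in\Z/l\Z$. So the lower limit is at least $t_0/\pi$.
\end{proof}

\begin{remark}
The proof of Lemma~\ref{lem:tensor} uses only the density of the commensurator. The proof of Theorem~\ref{thm:generators} (1) therefore gives a dichotomy for every cocompact arithmetic lattice in $G$, of simplest type or not. Either the first non-zero Laplace eigenvalue is bounded away from zero on all finite covers, or the eigenvalues of the finite covers are dense in $[0,\rho^2]$.
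\end{remark}

\begin{thebibliography}{99}

\bibitem{BSB} M. W. Baldoni Silva and D. Barbasch, \emph{The unitary spectrum for real rank one groups}, Invent. Math. \textbf{72} (1983), 27--55.

\bibitem{BM} D. Barbasch and H. Moscovici, \emph{$L^2$-index and the Selberg trace formula}, J. Funct. Anal. \textbf{53} (1983), 151--201.

\bibitem{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BC} N. Bergeron and L. Clozel, \emph{Quelques cons\'equences des travaux d'Arthur pour la topologie des vari\'et\'es hyperboliques}, Invent. Math. \textbf{192} (2013), 505--532.

\bibitem{BW} A. Borel and N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{BLS} M. Burger, J.-S. Li and P. Sarnak, \emph{Ramanujan duals and automorphic spectrum}, Bull. Amer. Math. Soc. \textbf{26} (1992), 253--257.

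\bibitem{BS} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math. \textbf{106} (1991), 1--11.

\bibitem{Clozel} L. Clozel, \emph{D\'emonstration de la conjecture $\tau$}, Invent. Math. \textbf{151} (2003), 297--328.

\bibitem{Delorme} P. Delorme, \emph{Formules limites et formules asymptotiques pour les multiplicit\'es dans $L^2(G/\Gamma)$}, Duke Math. J. \textbf{53} (1986), 691--731.

\bibitem{FJ} M. Flensted-Jensen, \emph{Spherical functions on a simply connected semisimple Lie group II}, Math. Ann. \textbf{228} (1977), 65--92.

\bibitem{Hirai} T. Hirai, \emph{On irreducible representations of the Lorentz group of $n$-th order}, Proc. Japan Acad. \textbf{38} (1962), 258--262.

\bibitem{Kazhdan} D. Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977), 235--248.

\bibitem{Knapp} A. W. Knapp, \emph{Representation theory of semisimple groups}, Princeton University Press, 1986.

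\bibitem{Kraljevic} H. Kraljevi\'c, \emph{Representations of the universal covering group of the group $SU(n,1)$}, Glasnik Mat. \textbf{8(28)} (1973), 23--72.

\bibitem{LS} A. Lubotzky and Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}, Contemp. Math. \textbf{347} (2004), 173--189.

\bibitem{Millson} J. J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem{MR} J. J. Millson and M. S. Raghunathan, \emph{Geometric construction of cohomology for arithmetic groups I}, Proc. Indian Acad. Sci. Math. Sci. \textbf{90} (1981), 103--123.

\bibitem{Ottoson} U. Ottoson, \emph{A classification of the unitary irreducible representations of $SU(N,1)$}, Comm. Math. Phys. \textbf{10} (1968), 114--131.

\bibitem{PS} R. Phillips and P. Sarnak, \emph{The spectrum of Fermat curves}, Geom. Funct. Anal. \textbf{1} (1991), 80--146.

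\bibitem{Pukanszky} L. Puk\'anszky, \emph{The Plancherel formula for the universal covering group of $SL(R,2)$}, Math. Ann. \textbf{156} (1964), 96--143.

\bibitem{Randol} B. Randol, \emph{Small eigenvalues of the Laplace operator on compact Riemann surfaces}, Bull. Amer. Math. Soc. \textbf{80} (1974), 996--1000.

\bibitem{ST} M. Stover and D. Toledo, \emph{Residual finiteness for central extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties}, Pure Appl. Math. Q. \textbf{18} (2022), 1771--1797.

\bibitem{Thieleker} E. Thieleker, \emph{The unitary representations of the generalized Lorentz groups}, Trans. Amer. Math. Soc. \textbf{199} (1974), 327--367.

\bibitem{Venkataramana} T. N. Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. \textbf{125} (2001), 221--253.

\bibitem{Zhang} G. Zhang, \emph{Tensor products of complementary series of rank one Lie groups}, arXiv:1402.2950.

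\end{thebibliography}

\end{document}
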